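\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{A Higman embedding theorem for branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group embeds in a finitely presented just infinite branch group if and only if it has solvable word problem and is effectively residually finite. In particular, every finitely presented residually finite group has such an embedding. The branch groups can all be chosen with the same profinite completion.
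\end{abstract}

\maketitle

\section*{Introduction}

Every infinite finitely generated group has a just infinite quotient, that is, an infinite quotient all of whose proper quotients are finite. By the work of Wilson and Grigorchuk \cite{Wi,Gr}, a finitely generated just infinite group is either a branch group, or virtually a direct power of a simple group, or virtually a direct power of a hereditarily just infinite group. One would like to know how large these three classes are.

Delzant and Grigorchuk \cite{DG} proposed to describe the just infinite groups with Serre's property (FA). They showed that a finitely generated branch group has a fixed point on every $\mathbb R$-tree unless it maps onto $\mathbb Z$ or onto the infinite dihedral group. So all finitely generated just infinite branch groups have (FA), and in this case what remains is to understand the class itself.

Finitely generated branch groups are known to be plentiful. Building on constructions of P.~M.~Neumann \cite{Ne} and Segal \cite{Se}, Kionke and Schesler \cite{KS} embedded every finitely generated residually finite group in one. Bishop and Schesler \cite{BS} used an effective embedding of this kind to obtain a branch group with solvable word problem and unsolvable conjugacy problem. These methods do not yield finite presentations. Whether a finitely presented branch group exists at all is one of the open problems listed in \cite{BGS}, and we know of no example in the literature.

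In this article we determine the finitely generated subgroups of finitely presented branch groups. Following Rauzy \cite{Ra}, call a finitely generated group \emph{effectively residually finite} if there is an algorithm which, given a word representing a nontrivial element, produces a homomorphism to a finite group in which this element survives.

\begin{theorem}\label{A}
For a finitely generated group $H$ the following are equivalent:

a) $H$ has solvable word problem and is effectively residually finite;

b) $H$ embeds in a finitely presented residually finite group;

c) $H$ embeds in a finitely presented just infinite branch group.
\end{theorem}

The equivalence of a) and b) is Higman's embedding theorem \cite{Hi} for residually finite groups. Rauzy \cite{Ra} observed that a) is necessary, and proved that it does not follow from residual finiteness and solvability of the word problem. Condition c) makes the theorem a residually finite counterpart of the Boone--Higman conjecture on finitely presented simple groups, a proof of which has recently been announced \cite{O1}.

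\begin{corollary}\label{cor1}
Every finitely presented residually finite group, every finitely generated linear group, and every group generated by a finite automaton embeds in a finitely presented just infinite branch group. The latter group has a fixed point on every $\mathbb R$-tree.
\end{corollary}

This applies for instance to the first Grigorchuk group and to the indicable branch group of \cite{DG}.

The finite quotients of our groups do not depend on $H$. Let $K_k=\GL_{6\cdot 8^k}(\FF)$ act on the nonzero vectors of its natural module, and let $\mathbf W$ be the inverse limit of the iterated permutational wreath products $K_k\wr\dots\wr K_1\wr K_0$.

\begin{theorem}\label{B}
The branch group in Theorem \ref{A} can be chosen with the congruence subgroup property and with profinite completion $\mathbf W$.
\end{theorem}

\begin{corollary}\label{cor2}
No recursive function bounds the Dehn functions of all the finitely presented just infinite branch groups with profinite completion $\mathbf W$. In particular these groups form infinitely many quasi-isometry classes.
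\end{corollary}

The proof produces finitely presented groups $\Gamma_k$ with $\Gamma_k\simeq\Gamma_{k+1}\wr K_k$. The usual obstacle to finite presentability is that every level of the tree brings new relations. Here there is one relator $\rho$ whose sections are all the new relators of the next level, together with $\rho$ itself. This self-reference is in the spirit of the fixed point tilings of Durand, Romashchenko and Shen \cite{DRS}. The finite groups $K_k$ run a Minsky machine, one step per level (Section 2), and its output supplies the relations and the finite quotients of an overgroup of $H$ (Section 3). The groups $\Gamma_k$ are built in Section 4.

Several ingredients come from earlier work. Minsky machines were used in residually finite groups by Kharlampovich, Myasnikov and Sapir \cite{KMS}, and Steinberg groups underlie the recently announced finitely presented residually finite $2$-group \cite{O2}. We place finite quotients along a ray as in \cite{Se,KS}, isolate coordinates by commutators as in \cite{NN}, and kill homology by a mitosis as in \cite{BDH}.

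It would be interesting to know whether a branch group can be of type $F_\infty$, and whether a finitely presented branch group can map onto $\mathbb Z$, as the finitely generated example of \cite{DG} does.

\section{Definitions and notation}

Groups act on the right, $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. If $K$ acts on a finite set $X$, then $B\wr K=B^X\rtimes K$. We write $\iota_v\colon B\to B^X$ for the inclusion of the coordinate $v$, so that $\iota_v(b)^a=\iota_{va}(b)$ for $a\in K$. The \emph{sections} of $g=(g_v)_{v\in X}\,a$ are the $g_v$. They satisfy $(gh)_v=g_vh_{va}$.

A group acting faithfully and level transitively on a spherically homogeneous rooted tree is a \emph{branch group} if the rigid stabilizer of each level has finite index. This rigid stabilizer is the product, over the vertices $v$ of the level, of the subgroups supported on the subtree below $v$. Every nontrivial normal subgroup of a branch group contains the commutator subgroup of the rigid stabilizer of some level \cite{Gr}. The \emph{congruence subgroup property} means that every subgroup of finite index contains the stabilizer of a level.

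A group $P$ is \emph{superperfect} if $H_1(P,\mathbb Z)=H_2(P,\mathbb Z)=0$. The following facts are standard; for a) and b) see \cite[\S5]{Mi}.

\begin{lemma}\label{sp}
a) Two homomorphisms from a perfect group to a group $B$ which agree modulo the center of $B$ are equal.

b) A perfect group $P$ is superperfect if and only if every homomorphism $P\to \bar B$ lifts to every central extension $B\to\bar B$. A perfect central extension of a superperfect group has trivial kernel.

c) Free products, extensions and direct limits of superperfect groups are superperfect. In particular $B\wr K$ is superperfect if $B$ and $K$ are.
\end{lemma}

For $n\geq5$ the group $\GL_n(\FF)$ is superperfect. It is presented by the elementary transvections $\tau_{ab}$, $a\ne b$, and the Steinberg relations
\[
\tau_{ab}^2=1,\qquad [\tau_{ab},\tau_{bc}]=\tau_{ac}\ \ (a\neq c),\qquad [\tau_{ab},\tau_{cd}]=1\ \ (b\neq c,\ a\neq d);
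\]
see \cite[\S\S5, 9]{Mi}.

\begin{definition}
Put $D=\GL_5(\FF)$. A \emph{$D$-map} into a group is a homomorphism from $D$ to that group. A tuple of $D$-maps \emph{generates} the subgroup generated by their images. For a tuple $s$ of symbols, $F(s)$ is the free product of copies of $D$ indexed by $s$. A \emph{word} in $s$ is a product of factors $\alpha(d)$ with $\alpha\in s$, $d\in D$, and its \emph{length} is the number of factors.
\end{definition}

A presentation on such symbols always describes a quotient of $F(s)$. An equation between $D$-maps stands for the $|D|$ equations between their values.

We call the words of a construction \emph{short} if their lengths are bounded by an absolute constant, independent of all the data of the construction. The number of words and of symbols may depend on the data.

Fix for each $d\in D$ an expression $d=\prod_i[d_i',d_i'']$. For $D$-maps $\alpha,\beta$ put
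\[
(\alpha\wedge\beta)(d)=\prod_i[\alpha(d_i'),\beta(d_i'')].
\]
Then $\alpha\wedge\alpha=\alpha$, and $\alpha\wedge\beta$ is trivial if $\alpha$ or $\beta$ is trivial.

\section{A tower of finite linear groups}

Let $R_k=M_{2^k}(\FF)^{\otimes3}$, with rows and columns indexed by the cube $\{0,\dots,2^k-1\}^3$. The cube of $R_{k+1}$ consists of eight translates of the cube of $R_k$, so $R_{k+1}=M_8(\FF)\otimes R_k$.

We view $K_k$ as $\GL_6(R_k)$, acting on the space $V_k$ with basis $\{1,\dots,6\}\times\{0,\dots,2^k-1\}^3$. Its action on $X_k=V_k\setminus\{0\}$ is $2$-transitive. We have $V_k\subset V_{k+1}$, and we embed $K_k$ in $K_{k+1}$ by letting it fix the new basis vectors. Let $U$ be the span of the basis vectors $u_i=(1,0,0,i)$, $i\geq0$. We write $\GL(U)$ for the finitary linear group in this basis. It is a subgroup of $\bigcup K_k$ fixing the remaining basis vectors, and it contains a copy of every finite group.

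Let $\varepsilon_{ij}$ be the matrix units of $M_{2^k}(\FF)$ and let $S=\sum_i\varepsilon_{i,i+1}$. Placing $S$ or its transpose $S^T$ in one of the three tensor factors gives six elements of $R_k$, the \emph{shifts}. They generate $R_k$ as a ring, since $\varepsilon_{00}=1+S^TS$.

Denote by $e_{ij}(x)$, $x\in R_k$, the elementary matrices of $\GL_6(R_k)$. The upper left and lower right embeddings of $D$ in $\GL_6(\FF)\le K_k$ are the two \emph{scalar} $D$-maps. They generate $\GL_6(\FF)$. Let $\alpha_x$ be the first of them conjugated by $e_{61}(x)$. Then
\[
\alpha_x(e_{12}(1))^{-1}e_{12}(1)=e_{62}(x),
\]
so every $e_{ij}(x)$ is a short word in $\alpha_x$ and the scalar maps. Taking for $x$ the shifts, we see that every $K_k$ is generated by eight $D$-maps.

\begin{proposition}\label{tower}
Let $\mu_0,\mu_1,\dots$ be a computable sequence of tuples, all of one length, of $D$-maps into $\GL(U)$. There exist integers $1\le t_0<t_1<\cdots$, generating tuples $s_k$ of $D$-maps into $K_k$, all of one length, and finite sets $\mathcal R(s^-,s)$ and $\mathcal Z(s)$ of short words, such that for all $k\geq1$:

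(i) $K_{k+1}=(K_k*F(s))/\ncl{\mathcal R(s_k,s)}$, with $s$ corresponding to $s_{k+1}$;

(ii) $\mathcal Z(s_k)$ generates the stabilizer of $u_0$ in $K_k$;

(iii) a fixed subtuple of $s_k$, the \emph{output}, equals $\mu_n$ if $k=t_n$, and is trivial if $k$ is none of the $t_n$.
\end{proposition}

We need two lemmas. A \emph{system} is a finite set of sequences $x=(x_k)_{k\ge0}$, $x_k\in R_k$, such that for each member $x$ the $64$ entries of $x_{k+1}\in M_8(R_k)$ are noncommutative polynomials, independent of $k$, in the $k$-th terms of the members. A polynomial in the members can always be added to a system.

\begin{lemma}\label{machine}
Let $(Y_n^1,\dots,Y_n^h)_{n\geq0}$ be a computable sequence of tuples of finite square matrices over $\FF$, extended by zeros. There are integers $1\le t_0<t_1<\cdots$ and a system containing the shifts and sequences $z^1,\dots,z^h$, such that $z^i_k=\varepsilon_{00}\otimes\varepsilon_{00}\otimes Y^i_n$ if $k=t_n$, and $z_k^i=0$ if $k$ is none of the $t_n$.
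\end{lemma}

\begin{proof}
In $M_{2^k}(\FF)$ put $C=\varepsilon_{2^k-1,0}$ and $N=\sum_i\varepsilon_{i0}$. Passing from $k$ to $k+1$ replaces $S$, $C$, $N$ by
\[
\begin{pmatrix}S&C\\0&S\end{pmatrix},\qquad
\begin{pmatrix}0&0\\C&0\end{pmatrix},\qquad
\begin{pmatrix}N&0\\N&0\end{pmatrix}.
\]
So these matrices and their transposes, placed in each tensor factor, form a system.

Consider a device which holds matrices $Y^1,\dots,Y^h$, initially zero, and a pointer $(a,b)\in\mathbb N^2$, initially $(0,0)$. It accepts finitely many commands: move the pointer by one step, add $\varepsilon_{ab}$ to $Y^i$, and \emph{show}. Some computable sequence of commands makes it show the given tuples in order. By Minsky's simulation of Turing machines \cite[Ch.~14]{Mk}, this sequence is issued by a deterministic machine with two counters, initially empty. In each state this machine issues at most one command, and either increments a counter, or tests a counter and decrements it if it is positive. We let the initial state issue no command. Let $t_0,t_1,\dots$ be the times of the commands \emph{show}.

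At time $k$ the counters $n_1,n_2$, and all the pointer coordinates used so far, are at most $k<2^k$. Encode the situation at time $k$ by the following elements of $R_k$:
\[
\eta=\varepsilon_{00}\otimes\varepsilon_{00}\otimes\varepsilon_{ab},\qquad
y^i=\varepsilon_{00}\otimes\varepsilon_{00}\otimes Y^i,
\]
and, for each state $q$, the element $v_q$ equal to $\varepsilon_{0n_1}\otimes\varepsilon_{0n_2}\otimes1$ if $q$ is the current state and to $0$ otherwise. Then $b_q=v_q(N\otimes N\otimes1)$ is $\varepsilon_{00}\otimes\varepsilon_{00}\otimes1$ for the current state and $0$ for the others.

The same situation is encoded in $R_{k+1}$ by tensoring these elements with constant $8\times8$ matrices. One step is then given by polynomials in these elements, the shifts and $N\otimes N\otimes 1$. Indeed, right multiplication by $S$, $S^T$ or $\varepsilon_{00}$ in one of the first two factors performs an increment, a decrement of a positive counter, or a successful zero test. Left and right multiplications by shifts in the third factor move the pointer. Multiplication by $b_q$ selects the command of the current state. We therefore have a system, and we take $z^i=\sum b_qy^i$, summed over the states which issue \emph{show}.
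\end{proof}

The basis of $V_{k+1}$ is the union of $48$ translates of the cube of $R_k$, which we call \emph{blocks}. The first six form the basis of $V_k$. Let $\Pi\simeq\Sym(48)$ be the group of block permutations in $K_{k+1}$. It contains the group $\Sym(6)$ of block permutations in $K_k$.

\begin{lemma}\label{glue}
Suppose that two homomorphisms from $K_k$ and from $\Pi$ to a group $\Gamma$ agree on $\Sym(6)$, and that the image of the upper left $\GL_3(R_k)$ commutes with the image of $\Sym\{4,\dots,48\}$. Then they extend to a homomorphism $K_{k+1}\to\Gamma$.
\end{lemma}

\begin{proof}
We omit the two homomorphisms from the notation. For $j\le 3$, the upper left $\GL_j(R_k)$ commutes in $\Gamma$ with $\Sym\{j+1,\dots,6\}$ and with $\Sym\{4,\dots,48\}$, hence with $\Sym\{j+1,\dots,48\}$.

For distinct basis vectors $a,b$ of $V_{k+1}$, choose $\gamma\in\Pi$ with $a\gamma,b\gamma\in V_k$, and put $x_{ab}=\gamma\,\tau_{a\gamma,b\gamma}\,\gamma^{-1}\in\Gamma$. This element is unchanged if $\gamma$ is multiplied on the right by an element of $\Sym(6)$. So we may suppose that $\gamma$ sends the $j\le 2$ blocks containing $a,b$ to the first $j$ blocks, in a prescribed order. Two such choices differ by an element of $\Sym\{j+1,\dots,48\}$. Thus $x_{ab}$ does not depend on $\gamma$.

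A Steinberg relation involves at most four basis vectors, and one $\gamma$ moves them all into $V_k$. Hence $\tau_{ab}\mapsto x_{ab}$ defines a homomorphism. It extends the given one on $K_k$ and is equivariant for conjugation by $\Pi$. So it agrees with the given one on all transpositions, and therefore on $\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
Apply Lemma \ref{machine} to the matrices $\mu(d)-1$, where $\mu$ is a component of $\mu_n$ and $d\in D$. Add to the system the sequences $1$, $1+z^i$, $1+\varepsilon_{00}^{\otimes3}$, and $E\otimes1$ for the matrix units $E$ of $M_8(\FF)$. After also adding all intermediate terms of the defining polynomials, we can order the members so that each member $x$ satisfies, for all $k\ge1$, one of the rules
\[
x_k=1,\qquad x_k=x'_k+x''_k,\qquad x_k=x'_kx''_k,\qquad x_k=E\otimes \tilde x_{k-1}.
\]
Here $x',x''$ are earlier members and $\tilde x$ is any member.

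Let $s_k$ consist of the scalar maps, the maps $\alpha_{x_k}$ in the above order, and the output maps prescribed by (iii). An output map has the form $d\mapsto\mathrm{diag}(u(d),1,\dots,1)$, where the $u(d)$ are members of the system. It equals $h_2\wedge h_3$, where $h_j(d)$ is diagonal with entries $u(d)$ at place $1$, $u(d)^{-1}=u(d^{-1})$ at place $j$, and $1$ elsewhere. (We apply the formula for $\wedge$ to the functions $h_j$.) In characteristic $2$,
\begin{equation}\label{wh}
e_{12}(u)\,e_{21}(u^{-1})\,e_{12}(u)\begin{pmatrix}0&1\\1&0\end{pmatrix}=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}.
\end{equation}
So the values of the output maps are short words in the preceding maps.

Each element of $\Pi\le\GL_6(M_8(\FF))$ is a short word in $s_{k+1}$, independent of $k$; fix these words. Let $\mathcal R(s_k,s_{k+1})$ consist of the following relations:

(1) the multiplication table of $\Pi$;

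(2) the equality of the two words for each element of $\Sym(6)$;

(3) the commutation of $\Sym\{4,\dots,48\}$ with $e_{ij}(x_k)$, for $i,j\le3$ and all members $x$;

(4) an expression for each value of each map in $s_{k+1}$ in terms of $s_k$, the words for $\Pi$, and the earlier maps in $s_{k+1}$.

The expressions in (4) can be taken short and independent of $k$. Indeed $e_{ij}(E\otimes \tilde x_k)$ is a $\Pi$-conjugate of $e_{12}(\tilde x_k)$, the matrix $e_{ij}(1)\in K_{k+1}$ is a product of eight such conjugates, and sums and products of members correspond to products and commutators of elementary matrices.

By (4), the group on the right in (i) is generated by $K_k$ and $\Pi$. The matrices in (3) generate $\GL_3(R_k)$, so Lemma \ref{glue} gives an inverse to the natural map from this group to $K_{k+1}$. This proves (i).

For (ii), take $e_{12}(1+\varepsilon_{00}^{\otimes3})$ and the matrices $e_{ij}(x_k)$ with $i\ne1$. They fix $u_0$. By products and commutators they yield all $\tau_{ab}$ with $a\ne u_0$, and these generate the stabilizer.
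\end{proof}

The next lemma expresses many permutations as short words in few generators. It is what will allow a presentation to describe itself.

\begin{lemma}\label{pack}
For every $r$ there are $\lfloor r^2/2\rfloor$ short words in $2r+2$ symbols with the following property. Let $\Omega$ be a finite set of basis vectors of $\bigcup V_k$, and assign a permutation of $\Omega$ to each word. Then one can substitute for the symbols $D$-maps into some $K_{k_0}$ so that each word acts on $\Omega$ as the assigned permutation.
\end{lemma}

\begin{proof}
Choose $2r+2$ disjoint sets of $|\Omega|$ basis vectors, the first being $\Omega$, and use block matrices with respect to these sets. Let $x=\prod e_{ij}(x_{ij})$, where $3\le i\le r+2<j\le 2r+2$. The $r^2$ entries $x_{ij}$ list the assigned permutation matrices and their inverses, in positions fixed in advance. We have
\[
[[e_{1i}(1),x],e_{j2}(1)]=e_{12}(x_{ij}).
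\]
By \eqref{wh}, for each assigned permutation $u$ the matrix $\mathrm{diag}(u,u^{-1},1,\dots,1)$ is a product of bounded length of $x$, the $e_{1i}(1)$, the $e_{j2}(1)$, and the exchange of the first two sets. The product depends only on the positions of $u$ and $u^{-1}$. These $2r+2$ matrices have square $1$. By the Jordan normal form, each of them is, in a large $K_{k_0}$, the image of $e_{12}(1)\in D$ under a sum of standard and trivial representations.
\end{proof}

\section{A superperfect overgroup}

Let $\mathcal E$ be the class of finitely generated groups satisfying condition a) of Theorem \ref{A}. A group in $\mathcal E$ is always given together with its two algorithms.

\begin{lemma}\label{sharp}
From $H\in\mathcal E$ one can compute a group $H^\sharp\in\mathcal E$, generated by $16$ $D$-maps, and an embedding $H\to H^\sharp$. If $H$ is perfect, the embedding induces the zero map on $H_2(\,\cdot\,,\mathbb Z)$.
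\end{lemma}

\begin{proof}
Consider the HNN extension
\[
H^+=\langle H\times H,\ \nu\mid (h,1)^\nu=(h,h),\ h\in H\rangle .
\]
By Britton's lemma it has solvable word problem. A nontrivial reduced word stays reduced and nontrivial in $Q^+$, provided that finitely many computable elements of $H$ survive in the finite quotient $Q$ of $H$. The group $Q^+$ is finitely presented and virtually free, so a finite quotient detecting the word can be found by search. Thus $H^+\in\mathcal E$. Note that $(1,h)=[(h,1),\nu]$.

Let $g_1,\dots,g_n$ generate $H^+$, and take $K=K_k$ with $\dim V_k\geq4n$. In $H^+\wr K$ put $b=\prod_i\iota_{v_i}(g_i)$, where the $v_i$ are distinct basis vectors, and let $H^\sharp=\langle K,K^b\rangle$. Wreath products with finite groups and finitely generated subgroups preserve $\mathcal E$ effectively, so $H^\sharp\in\mathcal E$.

The group $H^\sharp$ contains $(b^{a'})^{-1}b^a$ for all $a,a'\in K$. Fix a basis vector $v$. For any $i,j$ we can choose two such elements whose supports meet only in $v$, and whose entries there are $g_i$ and $g_j$. Their commutator is $\iota_v([g_i,g_j])$. It follows that $H^\sharp$ contains $\iota_v([H^+,H^+])$, and that conjugation of this subgroup by any element of $\iota_v(H^+)$ is realized in $H^\sharp$. We embed $H$ by $h\mapsto\iota_v(1,h)$.

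If $H$ is perfect, then $\iota_v(H\times H)\le H^\sharp$. By the K\"unneth formula, the map induced on $H_2$ by $h\mapsto\iota_v(h,h)$ is the sum of those induced by $h\mapsto\iota_v(h,1)$ and $h\mapsto\iota_v(1,h)$. The first two homomorphisms are conjugate, so the third induces zero.
\end{proof}

We now generate presentations by a finite set of instructions. A \emph{register tuple} is a tuple $y=(\ba,\bb,\bz)$ of $16+16+32$ $D$-maps. An \emph{instruction} is one of the following sets of equations between an old register tuple $y^-$ and a new one $y$:
\[
\begin{array}{ll}
\textit{idle}: & y=y^-;\\
\textit{conjugate by }g: & \ba=\ba^-,\quad \bb=\bb^-,\quad \bz=(\bz^-)^g;\\
\textit{test}: & y=y^-,\quad \bz=(\ba,\bb);\\
\textit{shift}: & \ba=\bb^-,\quad \bz=(\ba,\bb).
\end{array}
\]
Here $g$ is a word of length one in $\ba,\bb$. To \emph{apply} an instruction to a group with register tuple $y^-$, we take its free product with $F(y)$, impose the equations, and take $y$ as the register tuple.

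Start with $\Lambda^{(0)}=F(\ba,\bb)$ and $\bz=(\ba,\bb)$. A sequence of instructions $I_0,I_1,\dots$ then gives finitely presented groups $\Lambda^{(0)}\to\Lambda^{(1)}\to\cdots$, where $\Lambda^{(n+1)}$ is obtained by applying $I_n$.

All these groups are superperfect. Indeed, each equation equates two $D$-maps, so by Lemma \ref{sp} a) it holds in a central extension as soon as it holds modulo the center. The claim follows by induction from Lemma \ref{sp} b) and c).

\begin{proposition}\label{program}
Let $H\in\mathcal E$. There are computable sequences of non-idle instructions $I_n$ and of homomorphisms $p_n\colon\Lambda^{(n)}\to\GL(U)$ such that, with $\Lambda=\varinjlim\Lambda^{(n)}$:

(i) each $\Lambda^{(n)}$ is generated by its register tuple;

(ii) the image of $\Lambda^{(0)}$ in $\Lambda$ contains a copy of $H$;

(iii) an element $g\in\Lambda^{(n)}$ is trivial in $\Lambda$ if and only if $p_m(g)=1$ for all $m\geq n$.
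\end{proposition}

\begin{proof}
Put $H_0=H^\sharp$ and $H_{i+1}=H_i^\sharp$, and let $\ba_i$ be the generating tuple of $H_i$. By Lemma \ref{sharp} the union $H_\infty$ of these groups is superperfect.

Suppose that the current group is generated by $\ba,\bb$, and that $\bz=(\ba,\bb)$. Let $w$ be a word in $\ba,\bb$. Conjugating successively by the factors of $w$, and then testing, has exactly the effect of making $w$ central. Afterwards we again have $\bz=(\ba,\bb)$.

We proceed in rounds $i=0,1,\dots$. During round $i$ the current group is generated by $\ba,\bb$, and maps onto $H_{i+1}$ by $\ba\mapsto\ba_i$, $\bb\mapsto\ba_{i+1}$. Let $E_i$ be the finite set of its elements given by words of length at most $i$ in the register tuples used so far. By enumerating consequences of the current presentation, rewrite these elements in terms of $\ba,\bb$. The round has three parts.

First, make central the elements of $E_i$ which are trivial in $H_{i+1}$. Second, for $\alpha\in\ba$ and $d\in D$, find a word $w(\bb)$ equal to $\alpha(d)$ in $H_{i+1}$, and make $\alpha(d)^{-1}w(\bb)$ central. The group is now generated by $\bb$ and its center. Being perfect, it is generated by $\bb$. Third, apply \emph{shift}. This renames $\bb$ as $\ba$ and adjoins a free factor $F(\bb)$, so the next round can start. This proves (i).

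We obtain an epimorphism $\Lambda\to H_\infty$. Each element of each $\Lambda^{(n)}$ has its image in $E_i$ for all large $i$, so the kernel is central. By Lemma \ref{sp} b) the kernel is trivial, and (ii) follows.

For $n$ in round $i$, define $p_n$ by composing $\Lambda^{(n)}\to H_{i+1}$ with a finite quotient in which all the nontrivial images of elements of $E_i$ survive. This gives (iii).
\end{proof}

\section{A finitely presented branch group}

Fix $H\in\mathcal E$ and the data of Proposition \ref{program}. We first write down a finite list of words, then define wreath recursions whose sections spell out this list.

\subsection*{The generators}
The sets $\mathcal R$, $\mathcal C$, $\mathcal W$ below consist of short words. Let $\ell$ be an absolute bound for their lengths. In particular $\ell$ does not depend on the number $L$ that we define next.

Let $d_1,\dots,d_L$ be a list of the nontrivial elements of $D$, repeated $\ell$ times. Take symbols $j=(j_1,\dots,j_L)$ and put
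\[
\rho=j_1(d_1)j_2(d_2)\cdots j_L(d_L),\qquad J=F(j)/\ncl{\rho}.
\]
The group $J$ is obtained from the Fuchsian group $\langle x_1,\dots,x_L\mid x_i^{n_i},\ x_1\cdots x_L\rangle$, where $n_i$ is the order of $d_i$, by amalgamating a copy of $D$ along each $\langle x_i\rangle$. An amalgam of residually finite groups over a finite subgroup is residually finite \cite{Ba}, so $J$ is residually finite. As $J$ is finitely presented, there is a computable sequence of homomorphisms $q_n\colon J\to\GL(U)$ such that each nontrivial element survives under infinitely many $q_n$.

Let $\omega$ be the standard representation of $D$ on the span of $u_0,\dots,u_4$. Let $d_0\in D$ be such that $\sigma=\omega(d_0)$ is the permutation $(u_0\,u_2)(u_1\,u_3)$. For each instruction $I$, let $o_{I,n}$ be $\omega$ if $I$ is $I_n$ or \emph{idle}, and the trivial $D$-map otherwise. Apply Proposition \ref{tower} to
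\[
\mu_n=\bigl(p_n(y),\ q_n(j),\ (o_{I,n})_I\bigr),
\]
and denote the corresponding output symbols in $s$ by $p$, $q$, $(o_I)_I$.

Let $r$ be a large integer, to be specified below. Append to every tuple $s_k$ the map $\omega$ and $2r+2$ further $D$-maps, independent of $k$, whose values will be chosen later in some $K_{k_0}$. For each appended symbol $\alpha$ add the equation $\alpha=\alpha^-$ to $\mathcal R$. Then Proposition \ref{tower} remains true for $k\ge k_0$.

Put $\Lambda_k=\Lambda^{(n)}$, where $n$ is the number of indices $i$ with $t_i\le k$. Thus $\Lambda_k$ is obtained from $\Lambda_{k-1}$ by applying an instruction $I(k)$, which is $I_n$ if $k=t_n$ and \emph{idle} otherwise. Define words in $s$ by
\[
\kappa_{\mathit{idle}}=o_{\mathit{idle}}(d_0),\qquad \kappa_I=o_I(d_0)\,\omega(d_0)\quad(I\neq\mathit{idle}).
\]
In $K_k$ we have $\kappa_I=1$ if $I=I(k)$, and $\kappa_I=\sigma$ otherwise.

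Take tuples of symbols $f^-,f$ of the same length as $s^-,s$, register tuples $y^-,y$, and one more symbol $c$. Put
\[
F=F(s^-,s,f^-,f,y^-,y,j,c),\qquad F'=F(s,f,y,j,c)\le F.
\]
The number $M$ of symbols of $F$ is $8r$ plus a constant independent of $r$.

\subsection*{The relators}
Let $\mathcal C$ be the set of the words
\[
[w,x^{\kappa_I}],
\]
where $I$ is an instruction, $w=\alpha(d)^{-1}\beta(d)$ for an equation $\alpha=\beta$ of $I$ and $d\in D$, and $x$ is a word of length one in $y^-,y$.

We call \emph{addresses} the words of Lemma \ref{pack} in the last $2r+2$ symbols of $s$. Introduce the following names:
\begin{itemize}
\item $\hat\alpha$, for each symbol $\alpha$ of $F$;
\item $\pi_\alpha$, for each symbol $\alpha$ in $f$, $y$ or $j$;
\item $\pi_1,\dots,\pi_{2M}$, the last of which is also written $\pi_c$.
\end{itemize}
Let $\pi'_1,\dots,\pi'_M$ be the names $\hat\alpha$ in some order, and let $\pi_i'=\pi_{i-1}$ for $M<i\le2M$. Reserve two addresses $a_\pi,b_\pi$ for each name $\pi$, and addresses $a_1,\dots,a_{2M}$. At most $10M$ addresses are used, all distinct. Put
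\[
W_\pi(d)=(c^{a_\pi}\wedge c^{b_\pi})(d),\qquad W_{\pi_0}(d)=1 .
\]
Let $\mathcal W\subset F'$ consist of the following relations, for all $d,d'\in D$:
\begin{align}
&W_{\hat\alpha}(d)W_{\hat\alpha}(d')=W_{\hat\alpha}(dd')&&\text{for all symbols }\alpha,\label{w1}\\
&[W_{\hat\alpha}(d),z]=[W_{\hat\alpha}(d),W_{\hat\beta}(d')^\sigma]=1&&\text{for all symbols }\alpha,\beta\text{ and }z\in\mathcal Z(s),\label{w2}\\
&W_{\pi_i}(d)=W_{\pi_{i-1}}(d)\,W_{\pi'_i}(d)^{a_i}&&\text{for }1\le i\le2M,\label{w3}\\
&\alpha(d)=W_{\pi_\alpha}(d)&&\text{for $\alpha$ in }f,y,j,c.\label{w4}
\end{align}
Finally put
\[
\mathcal S=\mathcal R(s^-,s)\cup\mathcal R(f^-,f)\cup\mathcal C\cup\mathcal W\cup\{\rho\}.
\]
As $r\to\infty$ we have $M=O(r)$ and $|\mathcal S|=O(M^2)$. We fix $r$ so large that
\[
r^2\geq20M\qquad\text{and}\qquad 2^M>|\mathcal S|.
\]
The first inequality ensures that there are enough addresses. The list $\mathcal S$ is now completely determined, although the values of the addresses are not.

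\subsection*{The wreath recursions}
Let $\Omega$ be a set of $5M2^M$ basis vectors containing $u_0,u_1$. A \emph{pattern} is a partial function $\pi$ from $\Omega$ to the symbols of $F$ which takes each value at most $2^M$ times. It defines a $D$-map
\[
[\pi](d)=\prod_{v\in\operatorname{dom}\pi}\iota_v\bigl(\pi(v)(d)\bigr)\in F^\Omega .
\]
Choose in $\Omega\setminus\{u_0,u_1\}$ distinct points $\xi_0,\xi_1,v_*$ and $v_w$ ($w\in\mathcal S$), and a set $\Omega_c$ of $M2^M$ further points. We turn the names into patterns as follows.

(1) $\hat\alpha$ has the single value $\alpha$, at $u_0$.

(2) The pattern of the $i$-th symbol of $f$ has the $i$-th symbol of $f^-$ at $\xi_0$, and the $i$-th symbol of $s^-$ at $\xi_1$.

(3) The pattern of the $i$-th symbol of $y$ has the $i$-th symbol of $y^-$ at $u_0$, and the $i$-th symbol of $p$ at $u_1$.

(4) The pattern of $j_i$ has $j_i$ at $v_\rho$, and the $i$-th symbol of $q$ at $v_*$. Its other values are as follows. Write each $w\in\mathcal S\setminus\{\rho\}$ as $\alpha_1(e_1)\cdots\alpha_n(e_n)$ with $n\le\ell$ and all $e_m\ne1$. Choose $i_1<\dots<i_n$ with $d_{i_m}=e_m$, and give the pattern of $j_{i_m}$ the value $\alpha_m$ at $v_w$.

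(5) $\pi_1\subset\dots\subset\pi_{2M}$ have their domains in $\Omega_c$, and $\pi_i$ is the disjoint union of $\pi_{i-1}$ and a permuted copy of $\pi'_i$, where $\pi_0$ is empty. Thus $\pi_c$ takes every value exactly $2^M$ times.

Assign to $a_i$ a permutation of $\Omega$ which carries $\pi_i'$ to its copy in (5). For a pattern $\pi$, choose a part of $\pi_c$ which is a permuted copy of $\pi$. Assign to $a_\pi$ and $b_\pi$ two permutations which both carry this part to $\pi$, and which carry the rest of $\Omega_c$ to two disjoint sets. Lemma \ref{pack} now provides $k_0$ and values for the last $2r+2$ symbols of $s$, such that the addresses act on $\Omega$ by these permutations. We take $k_0\geq3$ with $\Omega\subset V_{k_0}$. By construction,
\begin{equation}\label{extract}
[\pi_c]^{a_\pi}\wedge[\pi_c]^{b_\pi}=[\pi].
\end{equation}

From now on $k>k_0$. Define a homomorphism
\[
\psi_k\colon F'\to F\wr K_k=F^{X_k}\rtimes K_k
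\]
by sending $s$ to $s_k$, and each other symbol $\alpha$ to $[\pi_\alpha]$. By \eqref{extract} we have $\psi_k(W_\pi(d))=[\pi](d)$, so $\psi_k$ kills $\mathcal W$. It also kills the relators of $K_k$ written in $s$. The following elements of $F'$ are mapped into $F^{X_k}$, and their sections are trivial except for those listed:
\begin{equation}\label{table}
\begin{array}{l|l}
\text{element of }F' & \text{sections}\\ \hline
w(f),\ w\text{ a relator of }(K_k,s_k) & w(f^-),\ \ w(s^-)\\
w(y),\ w\text{ a relator of }\Lambda_k & w(y^-),\ \ w(p)\\
\rho & \text{each }w\in\mathcal S\text{, at }v_w;\ \ \rho(q)\text{, at }v_*
\end{array}
\end{equation}

\subsection*{The groups}
Let $A_k$ and $P_k$ be copies of $K_k$. Map $F$ onto the free product $A_k*P_k*\Lambda_k*F(j,c)$ by sending $(s^-,s)$ to $(s_{k-1},s_k)$ in $A_k$, sending $(f^-,f)$ to $(s_{k-1},s_k)$ in $P_k$, and sending $(y^-,y)$ to the old and new register tuples of $\Lambda_k$. Put
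\[
\Delta_k=\bigl(A_k*P_k*\Lambda_k*F(j,c)\bigr)/\ncl{\mathcal W},\qquad \Gamma_k=\Delta_k/\ncl{\rho}.
\]
These groups are perfect and finitely presented. Both $F$ and $F'$ map onto them, by maps which we call \emph{natural}.

\begin{lemma}\label{theta}
There is a homomorphism $\theta_k\colon F\wr K_k\to\Delta_k$ such that $\theta_k\psi_k$ is the natural map and $\theta_k\iota_{u_0}(\alpha(d))=W_{\hat\alpha}(d)$ for all symbols $\alpha$. The group $\Delta_k$ is superperfect.
\end{lemma}

\begin{proof}
By \eqref{w1}, the rule $\alpha(d)\mapsto W_{\hat\alpha}(d)$ defines a homomorphism $F\to\Delta_k$. By \eqref{w2}, its image commutes with the stabilizer of $u_0$ in $A_k$, and with its own conjugate by $\sigma$. Since $A_k$ is $2$-transitive on $X_k$ and $\sigma$ moves $u_0$, this homomorphism and $K_k\to A_k$ extend to $F\wr K_k$. This defines $\theta_k$, and $\theta_k\psi_k$ is natural on $s$.

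By induction, \eqref{w3} gives $W_{\pi_i}(d)=\theta_k([\pi_i](d))$. So by \eqref{w4} the map $\theta_k\psi_k$ is natural on $c$. It is then natural on all the $W_\pi(d)$, which are words in $c$ and $s$. By \eqref{w4} again, it is natural on $f$, $y$ and $j$.

Consider a homomorphism from $\Delta_k$ to the quotient of a group $B$ by a central subgroup. The groups $A_k*P_k*\Lambda_k*F(j,c)$ and $F\wr K_k$ are superperfect, so their maps to this quotient have lifts $\lambda$ and $\tilde\theta$ to $B$. By Lemma \ref{sp} a), $\lambda$ and $\tilde\theta\psi_k$ agree on the perfect group $F'$. Hence $\lambda$ kills $\mathcal W$ and descends to $\Delta_k$.
\end{proof}

\begin{lemma}\label{rel}
a) All the words of $\mathcal S\setminus\{\rho\}$ are trivial in $\Delta_k$.

b) The kernel of the natural map $F\to\Gamma_{k+1}$ is the normal closure of the sections listed in \eqref{table}.
\end{lemma}

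\begin{proof}
a) Only the words $[w,x^{\kappa_I}]$ need an argument. If $I=I(k)$, then $w=1$ in $\Lambda_k$. Otherwise $\kappa_I=\sigma$. Both $w$ and $x$ lie in the image of $\Lambda_k$, which is generated by $y$. By Lemma \ref{theta} this image lies in $\theta_k(F^{\{u_0,u_1\}})$, which commutes with its conjugate by $\sigma$.

b) The words $w(f^-)$, $w(s^-)$, $w(y^-)$ are clearly trivial in $\Gamma_{k+1}$, and the words of $\mathcal S$ are trivial by a). The outputs $p$ and $q$ in $A_{k+1}$ are trivial unless $k+1=t_n$ for some $n$. In that case $\Lambda_k=\Lambda^{(n)}$, and they are given by the homomorphisms $p_n$ and $q_n$. So $w(p)$ and $\rho(q)$ are trivial in $A_{k+1}$.

Conversely, consider the quotient of $F$ by the listed sections. In it $\mathcal W$ and $\rho$ hold. By Proposition \ref{tower} (i), the tuples $(s^-,s)$ and $(f^-,f)$ satisfy all the relations of $K_{k+1}$. In particular $\kappa_I=1$ for $I=I(k+1)$. The words of $\mathcal C$ then say that the equations of $I$ hold modulo the center of the subgroup generated by $y^-,y$. By Lemma \ref{sp} a) they hold exactly. Since $y^-$ satisfies the relations of $\Lambda_k$, the tuple $(y^-,y)$ satisfies those of $\Lambda_{k+1}$. We have obtained all the defining relations of $\Gamma_{k+1}$.
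\end{proof}

\begin{proposition}\label{iso}
The map $\psi_k$ induces an isomorphism $\Psi_k\colon\Gamma_k\to\Gamma_{k+1}\wr K_k$.
\end{proposition}

\begin{proof}
As a quotient of $F'$, the group $\Gamma_k$ is defined by $\mathcal W$, the relators of $K_k$ written in $s$, and the left column of \eqref{table}. So $\Psi_k$ is well defined by Lemma \ref{rel} b).

Let $\theta\colon F\wr K_k\to\Gamma_k$ be induced by $\theta_k$. Then $\Psi_k\theta$ is the natural surjection $F\wr K_k\to\Gamma_{k+1}\wr K_k$, as one checks on $K_k$ and on $\iota_{u_0}(F)$. Hence $\Psi_k$ is onto. Moreover, if $B=\theta\iota_{u_0}(F)$, then the natural map from $F$ to $\Gamma_{k+1}$ factors as
\[
F\xrightarrow{\ \theta\iota_{u_0}\ }B\longrightarrow\Gamma_{k+1}.
\]
It suffices to prove that the second arrow is injective. Indeed, $\theta$ then descends to $\Gamma_{k+1}\wr K_k$, and gives a left inverse of $\Psi_k$ by Lemma \ref{theta}.

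Take an element of the left column of \eqref{table}, with sections $g_v$. It is trivial in $\Gamma_k$, so
\begin{equation}\label{prod}
\prod_{v\in X_k}\theta\iota_v(g_v)=1 .
\end{equation}
The subgroups $\theta\iota_v(F)$ commute with each other. So \eqref{prod} shows that $\theta\iota_v(g_v)$ is central in $\theta\iota_v(F)$. The maps $\theta\iota_v$ are all conjugate, and therefore each $g_v$ has central image in $B$. By Lemma \ref{rel} b), the map $B\to\Gamma_{k+1}$ is a central extension.

Since $\Delta_{k+1}$ is superperfect, its projection to $\Gamma_{k+1}$ lifts to $B$. By Lemma \ref{sp} a), the resulting map $F\to\Delta_{k+1}\to B$ equals $\theta\iota_{u_0}$. By Lemma \ref{rel} a), all the words of $\mathcal S\setminus\{\rho\}$ are then trivial in $B$, and so is $\rho(q)$. Thus, in equation \eqref{prod} for the element $\rho$, all factors are trivial except possibly $\theta\iota_{v_\rho}(\rho)$. This last factor must be trivial too, that is, $\rho=1$ in $B$. So the surjection $\Delta_{k+1}\to B$ descends to $\Gamma_{k+1}$, and it is inverse to $B\to\Gamma_{k+1}$.
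\end{proof}

Iterating the maps $\Psi_k$, we get an action of $\Gamma_k$ on the rooted tree $\mathcal T_k$ whose $n$-th level is $X_k\times\dots\times X_{k+n-1}$. The subgroup $A_k$ acts faithfully on the first level and has trivial sections.

\begin{lemma}\label{germ}
Let $g$ belong to one of the groups $P_k$, $F(c)$, $J$, $\Lambda_k$. If $g$ acts trivially on $\mathcal T_k$, then $g$ is trivial in $\Gamma_k$. Moreover the maps $\Lambda_k\to\Gamma_k$ and $\Lambda_k\to\Lambda$ have the same kernel.
\end{lemma}

\begin{proof}
If $g\in P_k$, its section at $\xi_1$ is the same element of $K_k$, viewed in $A_{k+1}$. If $g=c(d)$, one of its sections is the image of $d$ under a scalar map into $A_{k+1}$. If $g\in J$, its sections at the vertices $v_\rho^iv_*$, $i\ge0$, include $q_n(g)\in A_{t_n}$ for all $t_n>k$. In these three cases a trivial action forces $g=1$.

Let $g\in\Lambda_k=\Lambda^{(n)}$. Its section at $u_0^i$ is given by its image in $\Lambda_{k+i}$. Its section at $u_0^iu_1$ is $p_m(g)\in A_{t_m}$ if $k+i+1=t_m$, and is trivial otherwise. It fixes all the children of $u_0^i$, and its sections at the remaining children are trivial. So $g$ acts trivially if and only if $p_m(g)=1$ for all $m\geq n$. By Proposition \ref{program} (iii), this means that $g$ is trivial in $\Lambda$. In that case $g$ is trivial in some $\Lambda_{k+i}$, so all its sections at level $i$ are trivial. Then $g=1$ in $\Gamma_k$ by Proposition \ref{iso}.
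\end{proof}

\begin{proposition}\label{faithful}
The action of $\Gamma_k$ on $\mathcal T_k$ is faithful.
\end{proposition}

\begin{proof}
Measure length in $\Gamma_k$ with respect to the union of the images of $A_k$, $P_k$, $\Lambda_k$, $c(D)$ and $j_1(D),\dots,j_L(D)$. Every section of one of these generators is one of the corresponding generators of $\Gamma_{k+1}$, possibly trivial.

Suppose that a nontrivial element of some $\Gamma_k$, $k>k_0$, acts trivially. Choose such an element $g=g_1\cdots g_n$ of the smallest length over all $k$. By Proposition \ref{iso} some section $g_v$ is nontrivial, and it acts trivially on $\mathcal T_{k+1}$. It is a product of one section of each $g_i$. By minimality, none of these sections is trivial. So no $g_i$ belongs to $A_k$. Hence all the $g_i$ fix the first level, and all of them have a nontrivial section at the same vertex $v$.

The sections of $P_k$, $\Lambda_k$, $F(c)$ and $J$ are supported on four disjoint sets, namely $\{\xi_0,\xi_1\}$, $\{u_0,u_1\}$, $\Omega_c$ and $\{v_*\}\cup\{v_w:w\in\mathcal S\}$. So all the $g_i$ come from one of these four groups. This contradicts Lemma \ref{germ}.
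\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Branch groups are residually finite, so c) implies b). In a finitely presented residually finite group one can enumerate both the trivial words and the homomorphisms to finite groups. This gives a) for the group and for its finitely generated subgroups.

Assume a). Put $k=k_0+1$ and
\[
G=\Gamma_k\wr K_{k-1}\wr\dots\wr K_0 .
\]
This group is finitely presented. It contains $H$, by Lemma \ref{germ} and Proposition \ref{program} (ii). By Proposition \ref{faithful} it acts faithfully on the tree with levels $X_0\times\dots\times X_{n-1}$, and by Proposition \ref{iso}
\[
G=\Gamma_n\wr K_{n-1}\wr\dots\wr K_0\qquad\text{for all }n\geq k .
\]
So the action is level transitive, and for $n\ge k$ the stabilizer of level $n$ equals its rigid stabilizer, a direct power of the perfect group $\Gamma_n$. Hence $G$ is a branch group, and every nontrivial normal subgroup contains a level stabilizer. Therefore $G$ is just infinite, has the congruence subgroup property, and has profinite completion $\mathbf W$.
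\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
A finitely presented residually finite group satisfies b). A finitely generated linear group satisfies a), because finitely generated commutative rings are finitely presented and residually finite. A group generated by a finite automaton satisfies a), because triviality of an automaton is decidable and the actions on the levels are computable. A just infinite branch group maps neither onto $\mathbb Z$ nor onto the infinite dihedral group, so the last assertion follows from \cite[Corollary 1]{DG}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Suppose that one recursive function bounds all these Dehn functions, up to the usual equivalence. Then one recursive function eventually bounds the time complexity of the word problem in each of these groups, and in each of their finitely generated subgroups. By Theorem \ref{B} this applies to all finitely presented residually finite groups, which contradicts \cite[Theorem 4.18]{KMS}. Finally, each of the Dehn functions is recursive and is a quasi-isometry invariant, so there are infinitely many quasi-isometry classes.
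\end{proof}

\begin{thebibliography}{99}

\bibitem{BGS} L.~Bartholdi, R.~I.~Grigorchuk and Z.~\v{S}uni\'c, \emph{Branch groups}, Handbook of Algebra, vol.~3, North-Holland, 2003, 989--1112.

\bibitem{Ba} G.~Baumslag, \emph{On the residual finiteness of generalised free products of nilpotent groups}, Trans. Amer. Math. Soc. \textbf{106} (1963), 193--209.

\bibitem{BDH} G.~Baumslag, E.~Dyer and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

\bibitem{BS} A.~Bishop and E.~Schesler, \emph{A branch group with unsolvable conjugacy problem}, arXiv:2509.12161.

\bibitem{DG} T.~Delzant and R.~Grigorchuk, \emph{Homomorphic images of branch groups, and Serre's property (FA)}, Geometry and Dynamics of Groups and Spaces, Progr. Math. 265, Birkh\"auser, 2008, 353--375.

\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. \textbf{78} (2012), 731--764.

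\bibitem{Gr} R.~I.~Grigorchuk, \emph{Just infinite branch groups}, New Horizons in Pro-$p$ Groups, Progr. Math. 184, Birkh\"auser, 2000, 121--179.

\bibitem{Hi} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. Ser. A \textbf{262} (1961), 455--475.

\bibitem{KMS} O.~Kharlampovich, A.~Myasnikov and M.~Sapir, \emph{Algorithmically complex residually finite groups}, arXiv:1204.6506.

\bibitem{KS} S.~Kionke and E.~Schesler, \emph{Realizing residually finite groups as subgroups of branch groups}, arXiv:2212.07165.

\bibitem{Mi} J.~Milnor, \emph{Introduction to Algebraic $K$-Theory}, Ann. of Math. Studies 72, Princeton University Press, 1971.

\bibitem{Mk} M.~Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem{NN} B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem{Ne} P.~M.~Neumann, \emph{Some questions of Edjvet and Pride about infinite groups}, Illinois J. Math. \textbf{30} (1986), 301--316.

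\bibitem{O1} OpenAI, \emph{Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{An infinite finitely presented residually finite $2$-group}, preprint, 2026, github.com/openai/math.

\bibitem{Ra} E.~Rauzy, \emph{Obstruction to a Higman embedding theorem for residually finite groups with solvable word problem}, J. Group Theory \textbf{24} (2021), 445--452.

\bibitem{Se} D.~Segal, \emph{The finite images of finitely generated groups}, Proc. London Math. Soc. \textbf{82} (2001), 597--613.

\bibitem{Wi} J.~S.~Wilson, \emph{Groups with every proper quotient finite}, Proc. Cambridge Philos. Soc. \textbf{69} (1971), 373--391.

\end{thebibliography}

\end{document}
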